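\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\cx{{\mathbb C}}
\def\fg{{\mathfrak g}}
\def\fl{{\mathfrak l}}
\def\V{{\mathcal V}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\E{{\mathcal E}}
\def\A{{\mathcal A}}
\def\del{\overline\partial}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\title[Non-abelian Monopoles and the Concentration Principle]{Non-abelian Monopoles and the Concentration Principle on Symplectic Four-manifolds}
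\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Seiberg--Witten equations for an arbitrary compact connected group $G$ and unitary representation $R$ on a closed symplectic four-manifold, perturbed by $r$ times a rational central element. If the moment map is proper, then as $r\to\infty$ the energy and a central component of the curvature of any sequence of solutions subconverge to a $J$-holomorphic curve. This extends Taubes' theorem $SW\Rightarrow Gr$ to non-abelian groups. The conclusion persists under a weaker algebraic criterion, for solutions obeying a growth bound. Every nonzero nilpotent orbit in a complex semisimple Lie algebra gives an example in which the concentration is exponential and the structure group reduces away from the curve.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed symplectic four-manifold with a tamed almost complex structure $J$. A compact group $G$, a unitary representation $R$ and a central element $\zeta\in i\fg$ determine a system of Seiberg--Witten equations
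\begin{equation}\label{eq}
\begin{gathered}
\del_A\alpha+\del_A^*\beta=0,\qquad F_A^{0,2}=r\,m(\beta,\alpha),\\
i\Lambda F_A=r\big(\zeta-m(\alpha,\alpha)+m(\beta,\beta)\big)
\end{gathered}
\end{equation}
for a $G$-connection $A$ and an $R$-valued spinor $(\alpha,\beta)\in\Omega^{0}\oplus\Omega^{0,2}$. Here $m$ is the polarized moment map and $r>0$ is a parameter. For $G=U(1)$ and $R=\cx$, Taubes proved that solutions concentrate along $J$-holomorphic curves as $r\to\infty$ \cite{t3}. Our aim is to prove this for general $G$ and $R$.

The criterion for concentration is algebraic. We ask that the polynomial
\begin{equation}\label{W}
W=|\zeta-m(\alpha,\alpha)+m(\beta,\beta)|^2+4|m(\beta,\alpha)|^2
\end{equation}
be bounded away from zero outside a compact set. This holds whenever the moment map is proper, which is the usual condition for an a priori bound on the spinor. In that case {\em every} sequence of solutions with $r\to\infty$ subconverges to a $J$-holomorphic curve, in the sense of Theorem~\ref{main}. The criterion also holds for some improper moment maps, such as that of $U(N)$ with $N$ spinors. The conclusion then applies to solutions whose spinor has $L^2$ norm at most a small multiple of $\sqrt r$. When the zero set of $W$ is a single non-degenerate orbit, we prove in addition that solutions decay exponentially away from the curve (Theorem~\ref{expo}), and that solutions of degree zero are instantons for the stabilizer of the orbit (Theorem~\ref{canon}).

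The linear model for these results is the concentration principle for operators $D+s\A$ of Prokhorenkov--Richardson \cite{pr} and Maridakis \cite{m1,m2}. Maridakis showed that the operators on ``spinor-form pairs'', which model linearized Seiberg--Witten equations, satisfy the concentration condition, also after twisting by a non-abelian bundle. G.~Parker \cite{pa} applied the principle to generalized Seiberg--Witten equations in a different limit, in which the spinor diverges. On K\"ahler surfaces, non-abelian monopoles can be studied as holomorphic objects \cite{bg,ba,mu}. Feehan and Leness \cite{fl} have developed a program that applies them to symplectic four-manifolds, and \cite{nt} describes the current interest in systems with other groups. Taubes' theorem has been extended to singular forms and noncompact manifolds (see \cite{le}), but we know of no earlier version for a non-abelian group.

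Taubes' proof rests on a sharp pointwise bound for the anti-self-dual curvature, which leads to a monotonicity formula. No such bound is available for non-abelian groups, because instantons can bubble. Our proof never estimates the non-abelian part of $F_A^-$. We apply a relative invariant of the representation to the spinor, obtaining an almost holomorphic section of a {\em line} bundle, and we count the zeros of that section on two-dimensional slices. The Sobolev inequality on the space of slices takes the place of monotonicity. The slicing method is due to Jerrard--Soner \cite{js} and Alberti--Baldo--Orlandi \cite{abo}, and small energy theorems like that of Section~\ref{sec5} are familiar in Ginzburg--Landau theory \cite{lr}. For the abelian Higgs energy see \cite{ps,pps}, and for its relation with the abelian Seiberg--Witten equations see \cite{sh}. The closed form of Section~\ref{sec3} is the one used for symplectic vortices in \cite{cgs,mu}.

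Section~\ref{sec2} introduces the criterion and states the theorems. Sections~\ref{sec3} and \ref{sec4} prove convergence to a curve, and Section~\ref{sec5} proves exponential concentration. Section~\ref{sec6} gives examples. The main family comes from nilpotent orbits, and includes systems whose limits are branched covers of $X$ with group $S_3$, $S_4$ or $S_5$. We do not define invariants by counting solutions of \eqref{eq}, and we do not treat the converse problem of constructing solutions from curves.

\section{Concentration Principle for Non-abelian Monopoles}\label{sec2}

Let $(X,\sigma)$ be a closed connected symplectic four-manifold and let $J$ be an almost complex structure tamed by $\sigma$. Let $\omega$ be the $(1,1)$-part of $\sigma$, give $X$ the metric $\omega(\cdot,J\cdot)$, and define $\Lambda$ on 2-forms by $(\Lambda\Omega)\,dv=\Omega\wedge\omega$. The bundle $K=\Lambda^{2,0}$ carries the unitary connection whose $(0,1)$-part is $\del$. Hermitian products are conjugate-linear in the second argument. The algebraic data are:
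\begin{itemize}
\item a compact connected Lie group $G$, with an invariant inner product on $\fg$, extended to a Hermitian product on $\fg_\cx$;
\item a unitary representation $R$ of $G\times G_0$, where $G_0$ is an auxiliary compact connected group, possibly trivial;
\item a central element $\zeta\in i\fg$ that is {\em rational}: some positive multiple of $\la\cdot,\zeta\ra$ is the differential of a character of $G$.
\end{itemize}
Define $m:R\times R\to\fg_\cx$ by $\la m(u,v),\xi\ra=\la u,\xi v\ra$, and put $\mu(u)=m(u,u)\in i\fg$.

Fix a principal $G$-bundle $P$, and a principal $G_0$-bundle with a connection. Let $\mathbf R$ be the associated bundle with fiber $R$. The unknowns in \eqref{eq} are a connection $A$ on $P$ and sections $\alpha\in\Omega^0(\mathbf R)$, $\beta\in\Omega^{0,2}(\mathbf R)$, all smooth. When $J$ is compatible with $\sigma$, the operator $\sqrt2(\del_A+\del_A^*)$ is the twisted Dirac operator of the canonical $\mathrm{Spin}^c$ structure.

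It is useful to conjugate $\beta$. Put $S=R\oplus\overline R$ and $G'=G_0\times U(1)$, where $U(1)$ acts by scalars on $\overline R$. The $G_0$-bundle and $K$ define a $G'$-bundle $P'$ with a fixed connection $A'$, and
$$
\psi=(\alpha,\bar\beta)
$$
is a section of the bundle with fiber $S$ associated with $P$ and $P'$. We write $\nabla$ for its covariant derivative. The actions of $\fg$ and $\fg'$ on $S$ are extended complex-linearly. Their moment maps $\nu$ and $\nu'$ are defined by $\la\xi\psi,\psi\ra=\la\xi,\nu(\psi)\ra$ for $\xi\in\fg_\cx$, and likewise for $\fg'_\cx$ with any invariant inner product. Thus $\nu=\mu(\alpha)-\mu(\beta)$. Abbreviating $m=m(\beta,\alpha)$, the function \eqref{W} is $W=|\zeta-\nu|^2+4|m|^2$. We call its zero set $\V\subset S$ the {\em vacuum set}.

\begin{defn}[Concentrating triples]
The triple $(G,R,\zeta)$ is
\begin{itemize}
\item {\em concentrating} if $W$ has a positive lower bound outside a compact subset of $S$;
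\item {\em proper} if $\nu$ and $m$ vanish simultaneously only at $0$;
\item {\em massive} if it is proper, $G_0$ is trivial, and $\V$ is the $G$-orbit of a point $(u_0,0)$ with $\fg_\cx u_0=R$.
\end{itemize}
\end{defn}

For a proper triple, $|\nu|^2+4|m|^2\ge c|\psi|^4$ by homogeneity. Hence proper triples are concentrating. We say that a complex polynomial $f$ on $S$ has {\em weight} $\chi\in i\fg$ if $df_\psi(\xi\psi)=\la\xi,\chi\ra f(\psi)$ for all $\xi\in\fg_\cx$.

\begin{lemma}\label{vac}
Let $(G,R,\zeta)$ be a concentrating triple.
\begin{enumerate}
\item[(a)] $\V$ is a finite union of $G$-orbits. Each is preserved by $G'$, and on each of them $\nu'$ takes a constant central value.
\item[(b)] For some $k>0$ there is a polynomial of weight $k\zeta$ with no zero on $\V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Kempf--Ness theorem \cite{kn}: in a unitary representation, a $G_\cx$-orbit is closed exactly when it meets the zero set of the moment map, and it then meets that set in one $G$-orbit.

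(a) Put $\alpha_1=(\alpha+\beta)/\sqrt2$ and $\beta_1=(\beta-\alpha)/\sqrt2$. Then
\begin{gather*}
\mu(\alpha_1)-\mu(\beta_1)=m(\alpha,\beta)+m(\beta,\alpha),\\
2m(\alpha_1,\beta_1)=\big(m(\alpha,\beta)-m(\beta,\alpha)\big)-\nu,
\end{gather*}
and the last two terms lie in $\fg$ and $i\fg$ respectively. This substitution therefore identifies $\V$ equivariantly with $Y\cap\nu^{-1}(0)$, where $Y\subset S$ is the $G_\cx$-invariant affine variety $\{2m(\alpha,\beta)=-\zeta\}$. So there is a continuous bijection from the compact space $\V/G$ onto the affine variety $Y/\!/G_\cx$, which must then be finite. The connected group $G'$ preserves $\V$, hence each orbit in it. Finally, $\nu'$ is $G$-invariant and $G'$-equivariant.

(b) This is King's argument \cite{ki}. Let $G$ act on $\cx$ by a character with differential $-k_0\la\cdot,\zeta\ra$, where $k_0>0$. For $\psi\in\V$, the moment map of $S\oplus\cx$ vanishes at $(\psi,k_0^{-1/2})$. The $G_\cx$-orbit of this point is thus closed, and it is disjoint from $S\times0$. Some invariant polynomial $\sum_{j\ge1}f_jz^j$ separates the two sets. Here $f_j$ has weight $jk_0\zeta$, and $f_j(\psi)\ne0$ for some $j$. Choose such a polynomial for each orbit in $\V$, raise these to powers of a common weight, and take a generic linear combination.
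\end{proof}

By a {\em $J$-holomorphic curve} we mean a finite sum $\Sigma=\sum p_a\Sigma_a$, possibly empty, of irreducible closed $J$-holomorphic curves with positive integer multiplicities. The {\em energy density} of a solution is
$$
e=|\nabla\psi|^2+rW(\psi).
$$
Constants $c,C>0$ may depend on all the fixed data, but not on $r$ or on the solution.

\begin{theorem}[Concentration Principle]\label{main}
Let $(G,R,\zeta)$ be a concentrating triple. There are $c_0,r_0,C>0$ such that every solution of \eqref{eq} with $r\ge r_0$ and
\begin{equation}\label{growth}
\|\psi\|_2^2\le c_0r
\end{equation}
satisfies $\int_X(e+|\psi|^2)\le C$. If the triple is proper, then \eqref{growth} holds for every solution with $r\ge r_0$.

Every sequence $(A_n,\psi_n)$ of solutions satisfying \eqref{growth}, with $r_n\to\infty$, has a subsequence for which there are an orbit $\cO\subset\V$ and a $J$-holomorphic curve $\Sigma$ with the following properties. Put $\zeta'=\nu'(\cO)$, and let $k$ be as in Lemma~\ref{vac}.
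\begin{enumerate}
\item[(a)] $\dist(\psi_n,\cO)\to0$ in $L^2$.
\item[(b)] $\frac k{2\pi}\big(\la iF_{A_n},\zeta\ra+\la iF_{A'},\zeta'\ra\big)\to\Sigma$ as currents. In particular $\Sigma$ is Poincar\'e dual to the characteristic class represented by these forms.
\item[(c)] $\frac k{2\pi}e_n\,dv$ converges to the area measure of $\Sigma$, counted with multiplicity.
\end{enumerate}
\end{theorem}

For a massive triple, let $H\subset G$ be the stabilizer of $u_0$. Let $X(\delta)$ be the complement of the open $\delta$-neighborhood of $\Sigma$.

\begin{theorem}\label{expo}
If the triple is massive, the subsequence in Theorem~\ref{main} has the following further properties.
\begin{enumerate}
\item[(a)] For each $\delta>0$ and all sufficiently large $n$,
$$
\sup_{X(\delta)}\dist(\psi_n,\V)\le C\exp(-c\,\delta\sqrt{r_n}).
$$
\item[(b)] The singular sets $Z_n=\{x\in X\,|\,\fg_\cx\alpha_n(x)\ne R\}$ converge to the support of $\Sigma$ in the Hausdorff sense.
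\item[(c)] For large $n$, the spinor $\psi_n$ defines a reduction of $P$ to $H$ over $X(\delta)$. If $H$ is finite, then along a further subsequence these reductions are isomorphic, on each compact set and for large $n$, to a fixed principal $H$-covering of $X\setminus\Sigma$.
\end{enumerate}
\end{theorem}

The last statement concerns the number $\deg P=\int_X\la iF_A,\zeta\ra\wedge\sigma$, which does not depend on $A$. Its abelian case underlies Taubes' constraints on symplectic manifolds \cite{t1,t2}.

\begin{theorem}\label{canon}
For a massive triple there is an $r_0$, independent of $P$, such that the following holds for $r\ge r_0$. If $\deg P<0$, then \eqref{eq} has no solution. If $\deg P=0$, the solutions are exactly the pairs with $\psi\in\V$, $\nabla\psi=0$ and $F_A^+=0$, that is, the anti-self-dual connections on reductions of $P$ to $H$.
\end{theorem}

Replacing $(\zeta,\psi,r)$ by $(k\zeta,\sqrt k\,\psi,r/k)$ preserves \eqref{eq} and multiplies $e$ and $\zeta'$ by $k$. In the proofs we may therefore assume that $k=1$. We write $\ep=r^{-1/2}$.

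\section{Energy Identities}\label{sec3}

This section bounds the energy and shows that $\psi$ is almost holomorphic. For a solution of \eqref{eq}, define
$$
\bar e=|\del\psi|^2+2r|m|^2,\qquad j=\im\la\nabla\psi,\psi\ra,\qquad \Omega=\la iF_A,\zeta\ra+dj .
$$
Then $\bar e\le e$, the form $\Omega$ is closed, and $\int\Omega\wedge\sigma=\deg P$. Let $N:\Lambda^{1,0}\to\Lambda^{0,2}$ be the component of $d$ given by the Nijenhuis tensor.

\begin{lemma}\label{ident}
The form $\hat\Omega=\Omega+\la iF_{A'},\nu'(\psi)\ra$ satisfies
\begin{equation}\label{id1}
e=\Lambda\hat\Omega+2\bar e,\qquad |\hat\Omega^{0,2}|\le C(e\bar e)^{1/2}.
\end{equation}
For every smooth real function $u$,
\begin{equation}\label{id2}
\frac12\int u\bar e=\int\big\la\, uN\partial_A\alpha-uF_{A'}^{0,2}\alpha-\del u\wedge\del_A\alpha,\ \beta\,\big\ra .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $j$ gives
$$
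\hat\Omega=i\la\nabla\psi\wedge\nabla\psi\ra+\la iF_A,\zeta-\nu\ra .
$$
By the curvature equations,
$$
\Lambda\hat\Omega=|\partial\psi|^2-|\del\psi|^2+r|\zeta-\nu|^2,\qquad
|\hat\Omega^{0,2}|\le C\big(|\partial\psi||\del\psi|+r|m||\zeta-\nu|\big).
$$
This proves \eqref{id1}.

Since $\beta$ is self-dual, $\del_A^*\beta=-*\partial_A\beta$, which has the same norm as $\del\bar\beta$. The Dirac equation therefore gives
\begin{equation}\label{equal}
|\del_A\alpha|=|\del\bar\beta|,\qquad \tfrac12\bar e=|\del_A\alpha|^2+r|m|^2 .
\end{equation}
It also gives $\int u|\del_A\alpha|^2=-\int\la\del_A(u\,\del_A\alpha),\beta\ra$. Now \eqref{id2} follows from
$$
\del_A\del_A\alpha=(F_A^{0,2}+F_{A'}^{0,2})\alpha-N\partial_A\alpha
\qquad\mbox{and}\qquad
\la F_A^{0,2}\alpha,\beta\ra=r|m|^2 .
$$
\end{proof}

\begin{prop}\label{bound}
The first paragraph of Theorem~\ref{main} holds.
\end{prop}

\begin{proof}
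Put $\E=\int e$ and $\bar\E=\int\bar e$. The form $\sigma-\omega$ has type $(2,0)+(0,2)$. Integrating $\hat\Omega\wedge\sigma$ and using \eqref{id1}, we obtain
\begin{equation}\label{top}
|\E-\deg P|\le C(\E\bar\E)^{1/2}+C\int|\nu'(\psi)| .
\end{equation}
By \eqref{id2} with $u=1$, we have $\bar\E\le C\|\psi\|_2(\E^{1/2}+\|\psi\|_2)$. Young's inequality then yields
\begin{equation}\label{EL2}
\E\le C(1+\|\psi\|_2^2).
\end{equation}
Since the triple is concentrating, the set where $|\psi|$ exceeds a suitable constant has volume at most $C\E/r$. The inequalities of H\"older, Sobolev and Kato give
$$
\|\psi\|_2^2\le C+C(\E/r)^{1/2}\|\psi\|_4^2\le C+C(\E/r)^{1/2}(1+\|\psi\|_2^2).
$$
By \eqref{growth} and \eqref{EL2}, the coefficient $C(\E/r)^{1/2}$ is at most $\frac12$ when $c_0$ is small and $r_0$ is large. So $\|\psi\|_2$ and $\E$ are bounded.

For a proper triple, $|\psi|^2\le C(1+W)$, so $\|\psi\|_2^2\le C+C\E/r$. With \eqref{EL2}, this bounds $\|\psi\|_2$ for all solutions once $r$ is large.
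\end{proof}

From now on $(A_n,\psi_n)$ is a sequence as in Theorem~\ref{main}. The functions $|\psi_n|$ are bounded in $W^{1,2}$, hence in $L^4$.

\begin{lemma}\label{orbit}
After passing to a subsequence, $\dist(\psi_n,\cO)\to0$ in $L^2$ for one orbit $\cO\subset\V$.
\end{lemma}

\begin{proof}
Since $\int W(\psi_n)\to0$, the set $\V$ is nonempty and $\dist(\psi_n,\V)\to0$ in measure. For each orbit in $\V$ choose a $G\times G'$-invariant function $\varphi\in C_c^\infty(S)$ that equals $1$ near that orbit and $0$ near the others. The functions $\varphi(\psi_n)$ are bounded in $W^{1,2}$, and any subsequential limit takes only the values $0$ and $1$. Such a limit is constant. So along a subsequence $\dist(\psi_n,\cO)\to0$ in measure for a single orbit, and the $L^4$ bound gives convergence in $L^2$.
\end{proof}

By a {\em chart} we mean a closed coordinate domain over which $P'$ is trivialized. On a chart we write $\nabla=\nabla^0+a'$, where $a'$ is the connection form of $A'$. A $G$-invariant 1-form $\lambda$ on $S$ then gives a 1-form $\lambda_\psi(\nabla^0\psi)$ on the chart.

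\begin{lemma}\label{null}
Let $\lambda$ be a smooth $G$-invariant complex 1-form on $S$ with bounded first derivatives, whose pullback to $\cO$ vanishes. Then $\lambda_{\psi_n}(\nabla^0\psi_n)\to0$ as distributions, and $\lambda_{\psi_n}(\xi\psi_n)\to0$ in $L^1$ for each $\xi\in\fg'$.
\end{lemma}

\begin{proof}
For $p\in\cO$ and a small vector $w$ normal to $\cO$ at $p$, put $\varphi(p+w)=\lambda_p(w)$. Multiplying by a cutoff gives a $G$-invariant $\varphi\in C_c^\infty(S)$ with $\varphi=0$ and $d\varphi=\lambda$ at all points of $\cO$. Hence
$$
\big|\lambda_{\psi_n}(\nabla^0\psi_n)-d(\varphi(\psi_n))\big|\le C\dist(\psi_n,\cO)\,|\nabla^0\psi_n| .
$$
The right side tends to $0$ in $L^1$, and $\varphi(\psi_n)\to0$ in $L^2$. For the second claim, the action of $\fg'$ is tangent to $\cO$, so $|\lambda_\psi(\xi\psi)|\le C\dist(\psi,\cO)(1+|\psi|)$.
\end{proof}

\begin{cor}\label{hol}
$\int_X\bar e_n\to0$.
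\end{cor}

\begin{proof}
The form $\lambda=\la d\alpha,\beta\ra$ pulls back to zero on $\cO$, because $\la\xi\alpha,\beta\ra=\la\xi,m\ra$ for $\xi\in\fg$. If $u$ is supported inside a chart, the integrand on the right of \eqref{id2} is a combination, with fixed smooth compactly supported coefficients, of the quantities in Lemma~\ref{null}. So $\int u\bar e_n\to0$. Now use a partition of unity.
\end{proof}

\section{The Limiting Curve}\label{sec4}

Let $f$ be a polynomial of weight $\chi$ with no zero on $\V$. It transforms by a character of $G$, which defines a Hermitian line bundle $L$ with a connection induced by $A$. Put $\Phi=iF_L=\la iF_A,\chi\ra$. Then $|\Phi^+|^2\le Cr^2W$, and $\|\Phi\|_2^2=2\|\Phi^+\|_2^2-\int\Phi\wedge\Phi$, where the last integral is topological. Hence on each chart the density
\begin{equation}\label{h}
h=|\nabla^0\psi|^2+\ep^{-2}W+\ep^2|\Phi|^2
\end{equation}
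has bounded integral along our sequence.

Choose $\delta_0>0$ such that $f\ne0$ on the closed $2\delta_0$-neighborhood of $\V$. Choose a $G\times G'$-invariant cutoff $\rho$ supported there and equal to $1$ on the $\delta_0$-neighborhood $\cU$ of $\V$. On a chart, $s=f(\psi)$ is a section of $L$ with $\nabla s=df(\nabla^0\psi)$. Define
$$
\gamma=\rho(\psi)\,\im\frac{\nabla s}{s},\qquad
\Theta=\Phi+d\gamma=(1-\rho(\psi))\,\Phi+d(\rho(\psi))\wedge\im\frac{\nabla s}{s}.
$$
The form $\Theta$ is closed. Since $W\ge c$ outside $\cU$,
\begin{equation}\label{Theta}
|\Theta|+|\gamma|^2\le Ch .
\end{equation}

Let $(x,y)\in D\times D'$ be oriented coordinates on part of a chart, where $D$ and $D'$ are squares in $\R^2$. We study the slices $D_y=D\times\{y\}$, and put $M(y)=\int_{D_y}h\,dx$. For a $C^1$ function $v(x,y)$ with compact support in $x$, put $I_v(y)=\int_{D_y}v\,\Theta$. Differentiating in $y$, using $d\Theta=0$ and integrating by parts in $x$, we find
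\begin{equation}\label{BV}
|dI_v(y)|\le C\|dv\|_\infty M(y).
\end{equation}

\begin{lemma}\label{grid}
There is a constant $C_0$ such that each slice has a square grid of mesh $\ell=\ep(1+C_0M)$ with the following properties. On the boundary of each grid square $Q\subset D_y$ we have $\psi\in\cU$ and $\int_{\partial Q}h\le C/\ep$. The degrees $d_Q$ of $s$ on $\partial Q$ satisfy $\sum|d_Q|\le CM$. If $v$ vanishes within distance $2\ell$ of $\partial D_y$ and $x_Q$ is the center of $Q$, then
\begin{equation}\label{atoms}
\Big|I_v(y)-2\pi\sum_Q d_Q\,v(x_Q)\Big|\le C\ell M\|dv\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\psi\notin\cU$ at some point of a segment of length $\ep$. Either $\dist(\psi,\V)\ge\delta_0/2$ on the whole segment, and then $W\ge c$ there, or $\dist(\psi,\V)$ varies by at least $\delta_0/2$. In both cases the integral of $h$ over the segment is at least $c_1/\ep$, for a fixed $c_1>0$.

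Take $C_0=2/c_1$. The integral of $h$ over the lines of the grid, averaged over translations, is $2M/\ell<c_1/\ep$. Choose a translate for which it is less than $c_1/\ep$. Then $\psi\in\cU$ on every $\partial Q$. By Stokes' theorem $\int_Q\Theta=2\pi d_Q$, and the remaining claims follow from \eqref{Theta}.
\end{proof}

\begin{lemma}\label{pos}
Let $D_y$ be a $J$-holomorphic slice with holomorphic coordinate $x$. Suppose that $M_n(y)$ is bounded and that $\int_{D_y}\bar e_n\to0$. Then for large $n$ all the degrees $d_Q$ are non-negative.
\end{lemma}

\begin{proof}
Otherwise take squares of negative degree along a subsequence and rescale them to the unit square $Q$. Since $\ell_n/\ep_n$ is bounded, $\nabla^0\psi_n$ is then bounded in $L^2(Q)$ and in $L^2(\partial Q)$, and the curvature of $L$ is bounded in $L^2(Q)$. As $|\psi_n|$ is bounded on $\partial Q$, it is bounded in every $L^p(Q)$, $p<\infty$. Because $f$ is a complex polynomial, $s_n$ is bounded in every $L^p$, $\nabla s_n$ is bounded in $L^{3/2}$, and $\nabla^{0,1}s_n\to0$ in $L^{3/2}$. For the last point, note that the rescaled form $a'$ tends to zero uniformly.

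Trivialize $L|_Q$ so that its connection form is $\del w_n-\partial w_n$, where the real function $w_n$ is a multiple of the Newtonian potential of the curvature. Then $w_n$ is bounded in $W^{2,2}(Q)$. The functions $\tilde s_n=e^{w_n}s_n$ are bounded in $W^{1,3/2}(Q)$ and in $W^{1,2}(\partial Q)$. They satisfy $|\tilde s_n|\ge c$ on $\partial Q$, and $\del\tilde s_n\to0$ in $L^{3/2}$. A subsequence converges weakly on $Q$, and uniformly on $\partial Q$, to a holomorphic function whose trace is continuous, nowhere zero and of negative degree. Approximation by dilations shows that this function is the Poisson integral of its trace, so it is continuous up to the boundary. This contradicts the argument principle.
\end{proof}

We will use three known results.
\begin{enumerate}
\item[(F1)] A normal 2-current in $\R^4$ is integer rectifiable if, for every linear projection onto $\R^2$, almost every slice is a finite integer combination of point masses \cite{wh,je}. By restriction to generic small cubes, this applies locally to closed currents of finite mass.
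\item[(F2)] For each complex line in $T_pX$ there are coordinates near $p$ whose slices are $J$-holomorphic, with holomorphic coordinate $x$, and whose slice through $p$ is tangent to that line \cite[\S5]{t3}.
\item[(F3)] A closed integer rectifiable 2-current in $X$ whose tangent planes are positively oriented complex lines is a $J$-holomorphic curve \cite{rt}. The hypothesis of \cite{rt}, that $J$ is locally compatible with a symplectic form, always holds in dimension four \cite{lej}.
\end{enumerate}

By \eqref{Theta} we may assume that, on each member of a finite cover by charts, $\frac1{2\pi}\Theta_n$ converges to a closed current $T_f$ of finite mass.

\begin{prop}\label{cycle}
The current $T_f$ is integer rectifiable, and its tangent planes are positively oriented complex lines.
\end{prop}

\begin{proof}
Fix any coordinates $(x,y)$ as above and a function $v\in C_c^1(D)$. By \eqref{BV}, the functions $I_{v,n}$ are bounded in $W^{1,1}(D')$. They therefore converge in $L^1$, and the limit is $2\pi$ times the slice of $T_f$ evaluated on $v$. Pass to a subsequence such that for almost every $y$ this convergence holds for a countable dense set of $v$, and $\int_{D_y}\bar e_n\to0$. The latter is possible by Corollary~\ref{hol}.

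By Fatou's lemma, for almost every $y$ there is a further subsequence along which $M_n(y)$ is bounded. Along it $\ell_n\to0$, so by \eqref{atoms} the slice of $T_f$ is a limit of integer combinations of boundedly many point masses. It is thus such a combination itself. By (F1), $T_f$ is integer rectifiable.

For coordinates as in (F2), Lemma~\ref{pos} shows that almost all slices are non-negative. Choose countably many such coordinate systems, so that at each point the tangent lines of their slices are dense among complex lines. Then almost every oriented tangent plane $\Pi$ of $T_f$ satisfies $\Pi\wedge l\ge0$ for every complex line $l$. Regard $\Pi$ and $l$ as unit decomposable 2-forms, so that their self-dual and anti-self-dual parts all have length $1/\sqrt2$. We have $l^+=\omega/2$, while $l^-$ is arbitrary. Taking $l^-=\Pi^-$ gives $\la\Pi^+,\omega/2\ra\ge\frac12$. Hence $\Pi^+=\omega/2$, and $\Pi$ is a positively oriented complex line.
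\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to prove (b) and (c). Take $f$ of weight $\zeta$, and consider the 1-form
\begin{equation}\label{lambda}
\lambda=\im\la d\psi,\psi\ra-\rho\,\im\frac{df}{f}
\end{equation}
on $S$. For $\psi\in\V$ and $\xi\in\fg_\cx$ we have $\lambda_\psi(\xi\psi)=\im\la\xi,\nu-\zeta\ra=0$. On a chart,
$$
j-\gamma=\lambda_\psi(\nabla^0\psi)-\la ia',\nu'(\psi)\ra .
$$
By Lemmas~\ref{orbit} and \ref{null}, this converges to $-\la ia',\zeta'\ra$ as a distribution. Now $\Omega-\Theta=d(j-\gamma)$, and $d\la ia',\zeta'\ra=\la iF_{A'},\zeta'\ra$ because $\zeta'$ is central. Therefore
\begin{equation}\label{conv}
\Omega_n+\la iF_{A'},\zeta'\ra\longrightarrow2\pi T_f .
\end{equation}
The left side is globally defined, so the local currents $T_f$ agree on overlaps. By Proposition~\ref{cycle} and (F3), they form a $J$-holomorphic curve $\Sigma$.

Since $\nu'(\psi_n)\to\zeta'$ and $\bar e_n\to0$ in $L^1$, formulas \eqref{id1} and \eqref{conv} give $\int ue_n\to2\pi\int_\Sigma u\,\omega$ for every smooth $u$. This is (c). It follows that $\nabla\psi_n\to0$ in $L^2_{loc}(X\setminus\Sigma)$, and hence in $L^{4/3}(X)$. As $\psi_n$ is bounded in $L^4$, we get $j_n\to0$ in $L^1$. So \eqref{conv} implies (b).
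\end{proof}

Other characters give curves with the same components.

\begin{cor}\label{others}
In Theorem~\ref{main}, let $f$ be a polynomial with no zero on $\V$ that transforms by a character of $G\times G'$. Let $L_f$ be the line bundle associated with that character. Then $\frac i{2\pi}F_{L_f}$ subconverges to a non-negative integer combination of the components of $\Sigma$.
\end{cor}

\begin{proof}
Let $(\chi,\chi')$ be the weight of $f$. Since $\nabla\psi_n\to0$ in $L^1$, we have $\gamma_n\to\la ia',\chi'\ra$, so $\frac i{2\pi}F_{L_f}\to T_f$. Also
$$
|\Theta|\le C\big(|\nabla\psi|^2+W+W^{1/2}|\Phi|\big),
$$
which tends to zero in $L^1_{loc}(X\setminus\Sigma)$. Thus the curve $T_f$ is supported in $\Sigma$.
\end{proof}

\section{Exponential Concentration}\label{sec5}

In this section the triple is massive. Restricting to $R$ and normalizing, we may take the polynomial $f$ of weight $\zeta$ to depend on $\alpha$ alone, with $|f|=1$ on $\V$. Then $s$, $\gamma$ and $\Theta$ are globally defined. The estimates \eqref{Theta}, \eqref{BV} and Lemma~\ref{grid} hold with $\nabla$ in place of $\nabla^0$, that is, with $h=e+\ep^2|\Phi|^2$. The connection $A'$ acts only on $\beta$, and $|\nu'(\psi)|\le C|\beta|^2$.

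\begin{lemma}\label{alg}
For all $\psi\in S$ and $u\in R$,
\begin{gather}
\dist(\psi,\V)^2\le CW(\psi),\label{coer}\\
\dist(u,Gu_0)^2\le|u|^2-|u_0|^2-\log|f(u)|^2.\label{KN}
\end{gather}
\end{lemma}

\begin{proof}
At $(u_0,0)$, the quadratic part of $W$ is $|d\mu(\dot\alpha)|^2+4|m(\dot\beta,u_0)|^2$. The second term vanishes only if $\dot\beta\perp\fg_\cx u_0=R$. Write $\dot\alpha=\xi_1u_0+\xi_2u_0$ with $\xi_1\in\fg$ and $\xi_2\in i\fg$. Then $\la\xi_2,d\mu(\dot\alpha)\ra=2|\xi_2u_0|^2$. So the Hessian of $W$ is non-degenerate normal to $\V$. Together with properness, this gives \eqref{coer}.

The orbit $G_\cx u_0$ is open, hence dense. It is thus enough to prove \eqref{KN} for $u=e^\xi v$, with $v\in Gu_0$ and $\xi\in i\fg$. Decompose $v=\sum v_i$ into eigenvectors of $\xi$, with distinct eigenvalues $t_i\in\R$. Then $\log|f(u)|^2=2\la\xi,\zeta\ra=2\sum t_i|v_i|^2$, so the right side of \eqref{KN} is
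$$
\sum(e^{2t_i}-1-2t_i)|v_i|^2\ \ge\ \sum(e^{t_i}-1)^2|v_i|^2=|u-v|^2 .
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{canon}]
By \eqref{coer}, $|\beta|^2\le C\ep^2e$. So \eqref{id2} gives $\bar\E\le C\ep\E$, and \eqref{top} becomes $|\E-\deg P|\le C\ep^{1/2}\E$, with $C$ independent of $P$. For large $r$ it follows that $0\le\E\le2\deg P$. If $\E=0$, then $\nabla\psi=0$ and $\psi\in\V$, and the curvature equations say that $F_A^+=0$. Conversely, every such pair solves \eqref{eq}.
\end{proof}

The next lemma is our substitute for a monotonicity formula. Put
$$
\theta(p,t)=t^{-2}\int_{B(p,t)}h .
$$

\begin{lemma}\label{step}
There are $t_0,C_1>0$ such that if $\ep\le t\le t_0$ and $\theta=\theta(p,t)\le1$, then
$$
\theta(p,t/8)\le C_1\big(\ep/t+\theta^{1/2}\big)\,\theta .
$$
\end{lemma}

\begin{proof}
We may assume that $t\ge100\ep$, since otherwise the claim is trivial for large $C_1$. Write $B_t=B(p,t)$ and $\E_t=\int_{B_t}h$. Let $u\ge0$ be a cutoff supported in $B_{t/4}$, equal to $1$ on $B_{t/5}$, with $|du|\le C/t$.

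The form \eqref{lambda} now vanishes on {\em all} vectors of $S$ at points of $\V$, because $\fg_\cx u_0=R$ and $\beta=0$ there. With \eqref{coer}, this gives
$$
|j-\gamma|+|\beta||\nabla\psi|\le C\dist(\psi,\V)|\nabla\psi|\le C\ep e .
$$
We use \eqref{id1} and \eqref{id2}, substitute $\Omega=\Theta+d(j-\gamma)$, and integrate by parts. The result is
\begin{equation}\label{loc}
\int ue\le\int u\,\Theta\wedge\omega+C\frac\ep t\,\E_t .
\end{equation}

Work in the cube $[-t/3,t/3]^4$ of normal coordinates at $p$. The first term on the right of \eqref{loc} is a sum of six integrals $\int I_v(y)\,dy$, one for each coordinate plane, with $v$ supported in $B_{t/4}$ and $|dv|\le C/t$. Fix $M_0>0$ so small that $M\le M_0$ forces $\ell\le2\ep$ and $d_Q=0$ for all $Q$ in Lemma~\ref{grid}. On slices with $M\le M_0$, \eqref{atoms} gives $|I_v|\le C\ep M/t$. The other slices form a set of measure at most $C\E_t$. By \eqref{BV} and the planar Sobolev inequality,
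$$
\|I_v\|_{L^2}\le C\|dI_v\|_{L^1}\le C\E_t/t .
$$
By the Cauchy--Schwarz inequality, those slices contribute at most $C\E_t^{3/2}/t$. Hence
\begin{equation}\label{edecay}
\int_{B_{t/5}}e\le C\big(\ep/t+\theta^{1/2}\big)\E_t .
\end{equation}

It remains to estimate $\Phi$. We have $d\Phi^-=-d\Phi^+$, and $d$ has injective symbol on anti-self-dual forms. At unit scale, the interior elliptic estimate thus bounds $\|\Phi\|_{L^2}$ by $\|\Phi^+\|_{L^2}+\|\Phi\|_{W^{-3,2}}$ on a larger ball. Since $\Phi=\Theta-d\gamma$ and $L^1\subset W^{-3,2}$, rescaling gives
$$
\|\Phi\|_{L^2(B_{t/8})}\le C\big(\|\Phi^+\|_{L^2(B_{t/5})}+t^{-2}\|\Theta\|_{L^1(B_t)}+t^{-1}\|\gamma\|_{L^2(B_t)}\big).
$$
By \eqref{Theta}, and without using $\theta\le1$, it follows that
\begin{equation}\label{Fdecay}
\int_{B_{t/8}}\ep^2|\Phi|^2\le C\int_{B_{t/5}}e+C(\ep/t)^2(1+\theta)\,\E_t .
\end{equation}
The lemma follows from \eqref{edecay} and \eqref{Fdecay}.
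\end{proof}

Small energy at scale $\ep$ does not prevent the curvature of $A$ from concentrating at much smaller scales. It nevertheless controls the spinor pointwise.

\begin{lemma}\label{point}
If $r$ is large and $\theta=\theta(p,\ep)$ is small, then $\dist(\psi(p),\V)\le C\theta^{1/24}$.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula reads $\nabla^*\nabla\psi+F_A^+\cdot\psi=O(|\nabla\psi|+|\beta|)$. By the curvature equations,
$$
\la F_A^+\cdot\psi,\psi\ra=r\big(\la\nu-\zeta,\nu\ra+4|m|^2\big)\ge r(c|\psi|^4-C).
$$
The maximum principle gives $|\psi|\le C$.

Now multiply the metric by $r$, so that $B(p,\ep)$ becomes a unit ball $B_1$. With $q=W^{1/2}+|\nabla\psi|$, we have
$$
|\nabla^*\nabla\psi|\le Cq,\qquad |\Phi^+|\le C,\qquad \int_{B_1}(q^2+|\Phi|^2)\le C\theta .
$$
Let $\Gamma$ be the Green's function of $B_1$ with pole at $p$. For each cutoff $\eta$ equal to $1$ near $p$ there is a bounded function $\kappa$, supported in the support of $\eta$, such that
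\begin{equation}\label{green}
\varphi(p)=\int\eta\,\Gamma\,d^*d\varphi+\int\kappa\varphi\qquad\mbox{for all smooth }\varphi.
\end{equation}
Apply this to $|\psi|^2$, which satisfies $d^*d|\psi|^2\le C-|\nabla\psi|^2$. We obtain $\int_{B_{1/2}}\Gamma q^2\le C$. Splitting the next integral at radius $\tau=\theta^{1/6}$ gives
\begin{equation}\label{split}
\int_{B_{1/2}}\Gamma q\le C\tau+C\tau^{-2}\theta^{1/2}\le C\theta^{1/6}.
\end{equation}
Next, $d^*d|\beta|^2\le Cq-2|\nabla\beta|^2$ and $d^*d|\alpha|^2\le Cq$. Applying \eqref{green} to $|\beta|^2$ and to $|\alpha|^2-|u_0|^2$, and using \eqref{coer}, we get
\begin{equation}\label{upper}
|\beta(p)|^2+\int_{B_{1/4}}\Gamma|\nabla\beta|^2\le C\theta^{1/6},\qquad |\alpha(p)|^2\le|u_0|^2+C\theta^{1/6}.
\end{equation}

We now bound $|s(p)|$ from below. In an orthonormal frame,
$$
\nabla^*\nabla s=df(\nabla^*\nabla\alpha)-\sum_id^2f(\nabla_i\alpha,\nabla_i\alpha).
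$$
Since $d^2f$ is complex bilinear, the sum is $O(|\partial_A\alpha||\del_A\alpha|)$, which is $O(q|\nabla\beta|)$ by \eqref{equal}. Put the connection of $L$ in Coulomb gauge on $B_1$, with connection form $a$. Then $\|a\|_2\le C\theta^{1/2}$, and $|a|\le C$ on $B_{1/4}$ because $\Phi^+$ is bounded. Regarding $s$ as a function, we have
$$
|d^*ds|\le C\big(q+|a|+q|\nabla\beta|\big)\qquad\mbox{on }B_{1/4}.
$$
The bound \eqref{split} holds there with $|a|$ in place of $q$. So \eqref{upper} and the Cauchy--Schwarz inequality give $\int_{B_{1/4}}\Gamma|d^*ds|\le C\theta^{1/12}$.

Let $s_0$ be the mean of $s$ on $B_{1/4}$. The Poincar\'e inequality gives $\|s-s_0\|_2\le C\theta^{1/2}$, and then $\big||s_0|-1\big|\le C\theta^{1/2}$ by \eqref{coer}. Applying \eqref{green} to $s-s_0$, we conclude that $|f(\alpha(p))|\ge1-C\theta^{1/12}$. The lemma now follows from \eqref{KN} and \eqref{upper}.
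\end{proof}

\begin{proof}[Proof of Theorem~\ref{expo}]
(a) By Theorem~\ref{main}(c) and \eqref{Fdecay}, $h_n\to0$ in $L^1_{loc}(X\setminus\Sigma)$. Choose $N_0$ such that each ball of radius $t\le t_0$ is covered by $N_0$ balls of radius $t/8$ centered in it. Fix $K_0\ge8$ and $0<\theta_0\le1$ with
$$
C_1\big(K_0^{-1}+\theta_0^{1/2}\big)\le(2N_0)^{-1},
$$
and put $t_1=K_0\ep_n$. Let $t$ be the largest number of the form $8^it_1$ that does not exceed $\min(t_0,\delta/4)$. For large $n$ we have $t\ge t_1$, and $\theta(p,t)\le\theta_0$ for all $p\in X(\delta/2)$. Repeated use of Lemma~\ref{step} gives $\theta(p,t_1)\le\theta_0$ for these $p$.

One more application shows that $\varphi(p)=\int_{B(p,t_1/8)}h_n$ satisfies
$$
\varphi(p)\le\theta_0t_1^2\qquad\mbox{and}\qquad\varphi(p)\le\tfrac12\sup_{B(p,t_1)}\varphi\qquad\mbox{for }p\in X(\delta/2).
$$
Starting from $p\in X(\delta)$, the second inequality can be iterated $\lfloor\delta/(2t_1)\rfloor$ times. Hence $\theta(p,\ep_n)\le C\exp(-c\delta/\ep_n)$, and Lemma~\ref{point} applies.

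(b) The condition $\fg_\cx u=R$ defines the open orbit, which contains a neighborhood of $Gu_0$. By (a), $Z_n$ misses $X(\delta)$ for large $n$. Conversely, suppose that a ball misses $Z_n$ for infinitely many $n$. As $f$ has no zero on the open orbit, all the degrees $d_Q$ in that ball vanish. By the proof of Proposition~\ref{cycle}, so do the slices of $\Sigma$. Thus the ball misses $\Sigma$.

(c) The nearest point projection onto $\V\cong G/H$ is equivariant. By (a), it turns $\psi_n$ into a section of $P/H$ over $X(\delta)$. If $H$ is finite, a compact manifold with boundary has only finitely many principal $H$-coverings up to isomorphism. Exhaust $X\setminus\Sigma$ by such manifolds and take a diagonal subsequence.
\end{proof}

\begin{rem}
The zeroth order term of the linearization of \eqref{eq} is a spinor-form perturbation $\A_\psi$ as in \cite[\S\S5--6]{m1}. It is built from the maps $P^{odd}_\psi$ and $P^{ev}_\psi$ that let $\fg$-valued forms in $\Lambda^1$ and in $\Lambda^0\oplus\Lambda^{2,+}$ act on $\psi$. These two maps are intertwined by Clifford multiplication. At $\psi=(u,0)$ the first is a multiple of $a\mapsto a^{0,1}u$. So $\A_\psi$ is invertible at $(u,0)$ exactly when $\xi\mapsto\xi u$ is an isomorphism from $\fg_\cx$ to $R$. When $H$ is finite, Theorem~\ref{expo} therefore shows that the singular sets of the perturbations $\A_{\psi_n}$ eventually lie in any neighborhood of $\Sigma$.
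\end{rem}

\section{Examples}\label{sec6}

\noindent{\bf Example 1:} {\it The abelian equations.}
Let $G=U(1)$, $R=\cx$ and $\zeta=1$. Then
$$
W=(1-|\alpha|^2)^2+2|\beta|^2+2|\alpha\beta|^2+|\beta|^4,
$$
and the triple is massive, with $f=\alpha$ and $H$ trivial. Theorems~\ref{main} and \ref{expo} recover Taubes' convergence theorem, by an argument that applies directly to tamed $J$. For $\zeta=-1$ the vacuum is $\{\alpha=0,\ |\beta|=1\}$, and $f=\bar\beta$. The term in $\zeta'$ then contributes $c_1(K)$ to the class of the curve.

\medskip

\noindent{\bf Example 2:} {\it Nilpotent orbits.}
Let $u_0$ be a nonzero nilpotent element of a complex semisimple Lie algebra $\fl$. By the Jacobson--Morozov theorem there is a compact real form $\{x^*=-x\}$ of $\fl$ such that $u_0$, $\zeta=[u_0,u_0^*]$ and $u_0^*$ form an $\mathfrak{sl}_2$-triple. Let $\fl=\bigoplus\fl_j$ be the eigenspace decomposition of $\mathrm{ad}\,\zeta$. Let $G$ be the centralizer of $\zeta$ in the compact adjoint group, so that $\fg_\cx=\fl_0$, and take
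$$
R=\fl_2,\qquad \la x,y\ra=\tr(\mathrm{ad}\,x\circ\mathrm{ad}\,y^*).
$$
The element $\zeta$ is rational, because $\la\xi,\zeta\ra=\sum_j j\tr(\mathrm{ad}\,\xi|_{\fl_j})$ for $\xi\in\fl_0$.

\begin{lemma}\label{nil}
The triple $(G,\fl_2,\zeta)$ is massive.
\end{lemma}

\begin{proof}
Here $m(u,v)=[u,v^*]$ and $\la\mu(u),\zeta\ra=2|u|^2$. The Jacobi identity gives
$$
\la\mu(\alpha),\mu(\beta)\ra=|[\alpha,\beta^*]|^2-|[\alpha,\beta]|^2 .
$$
Consequently
\begin{align*}
|\nu|^2+4|m|^2&=|\mu(\alpha)|^2+|\mu(\beta)|^2+2|m|^2+2|[\alpha,\beta]|^2,\\
W&=|\zeta-\mu(\alpha)|^2+4|\beta|^2+|\mu(\beta)|^2+2|m|^2+2|[\alpha,\beta]|^2 .
\end{align*}
The first line shows that the triple is proper. The second shows that $\V=\{\beta=0,\ \mu(\alpha)=\zeta\}$. For such $\alpha$, the elements $\alpha,\zeta,\alpha^*$ form an $\mathfrak{sl}_2$-triple, so $[\fl_0,\alpha]=\fl_2$. Thus $\alpha$ and $u_0$ both lie in the unique open orbit, and $\alpha=e^\xi v$ with $v\in Gu_0$ and $\xi\in i\fg$. The function $t\mapsto\la\xi,\mu(e^{t\xi}v)\ra$ has derivative $2|\xi e^{t\xi}v|^2$ and takes equal values at $0$ and $1$. Hence $\alpha=v$.
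\end{proof}

Theorems~\ref{main}, \ref{expo} and \ref{canon} therefore apply, with no growth condition, to every nonzero nilpotent orbit. The group $H$ is a maximal compact subgroup of the centralizer of the $\mathfrak{sl}_2$-triple; see \cite{cm}. For the orbit in $\mathfrak{sl}(2N)$ with $N$ Jordan blocks of size two, $H=PU(N)$, and the solutions of degree zero are $PU(N)$ instantons. For distinguished orbits $H$ is finite, and three cases stand out:
\medskip
\begin{center}
\begin{tabular}{llcl}
orbit & $R$ & $\dim G$ & $H$\\[1mm]
$G_2(a_1)$ & $\mathrm{Sym}^3\cx^2$ & $4$ & $S_3$\\
$F_4(a_3)$ & $\cx^2\otimes\mathrm{Sym}^2\cx^3$ & $12$ & $S_4$\\
$E_8(a_7)$ & $\cx^4\otimes\Lambda^2\cx^5$ & $40$ & $S_5$
\end{tabular}
\end{center}
\medskip
By Theorem~\ref{expo}(c), a sequence of solutions of one of these systems determines a covering of $X$ of degree $3$, $4$ or $5$, possibly disconnected, whose branch locus lies in a $J$-holomorphic curve.

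Properness does not involve $\zeta$. Theorem~\ref{main} thus applies to the pairs $(G,\fl_2)$ with any other rational central element, whatever the vacuum set may be.

\medskip

\noindent{\bf Example 3:} {\it $U(N)$ with $N$ spinors.}
Let $G=G_0=U(N)$ act on $N\times N$ matrices from the left and right, and let $\zeta=1$. Then $\mathbf R=\Hom(E,V)$, where $E$ is any Hermitian bundle of rank $N$ with a fixed connection, and $A$ is a connection on $V$. This is the four-dimensional form of the non-abelian vortex equations of \cite{ht}. We have
$$
W=|1-\alpha\alpha^*+\beta\beta^*|^2+4|\beta\alpha^*|^2 .
$$
If $W\le\frac14$, then $\alpha\alpha^*\ge\frac12$. Hence $|\beta|^2\le2|\beta\alpha^*|^2\le\frac18$, and $\alpha$ is bounded as well. So the triple is concentrating, with $\V=U(N)\times0$ and $f=\det\alpha$. For solutions satisfying \eqref{growth}, Theorem~\ref{main} gives
$$
\frac i{2\pi}\big(\tr F_{A_n}-\tr F_E\big)\longrightarrow\Sigma,
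$$
where $\Sigma$ is a $J$-holomorphic curve dual to $c_1(V)-c_1(E)$.

For $N\ge2$ this triple is not proper. The theorem shows that there are no solutions with $C<\|\psi\|_2^2\le c_0r$, but it does not exclude larger ones. Those belong to the compactness problem for multiple spinors studied in \cite{hw}.

\end{document}
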